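\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}

\title{The strong Vu conjecture holds up to a double logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Write $\Delta$ and $\Delta_2$ for the maximum degree and maximum codegree of a graph. A strong form of Vu's conjecture, due to Cook, Kang, Robinson and Zwaneveld, predicts that the chromatic number is controlled by the larger of $\Delta/\log\Delta$ and $\Delta_2$. We prove this for all graphs, up to a factor $O(\log\log\Delta)$ in the second term. Moreover, we show that $(1+o(1))\Delta/\log\Delta$ colors suffice whenever $\Delta_2=o(\Delta/(\log\Delta\log\log\Delta))$. Earlier results required $\Delta_2\le\Delta/\log^{32}\Delta$, or $\Delta_2\le 2^{-7}\Delta/\log^7\Delta$ for a single independent set of the corresponding size. The exponent $1$ that we reach is optimal. The proof uses a weighted nibble in which every deletion is accompanied by a spectral correction of the surviving weights.
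\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Delta(G)$ be the maximum degree of a graph $G$. Let $\Delta_2(G)$ be its \emph{maximum codegree}, the largest size of $N(u)\cap N(v)$ over distinct vertices $u,v$. Vu~\cite{Vu} conjectured that, for fixed $\zeta>0$, graphs with $\Delta(G)\le\Delta$ and $\Delta_2(G)\le\zeta\Delta$ have (list) chromatic number at most $(\zeta+o(1))\Delta$. The statement extends Kahn's theorem on edge-coloring linear hypergraphs~\cite{Kahn}; see~\cite{HJK,KKO} for special cases.

When $\zeta$ may decrease with $\Delta$, there are two evident reasons for $\chi(G)$ to be large. The graph may contain a clique of order $\Delta_2(G)+2$. Or it may resemble a random regular graph, which has bounded codegrees and needs order $\Delta/\log\Delta$ colors. Cook, Kang, Robinson and Zwaneveld~\cite{CKRZ} proved that claw-free graphs satisfy $\chi(G)\le\Delta_2(G)+3$. They proposed that these two obstructions tell the whole story in general.

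\begin{conj}[Strong Vu Conjecture~\cite{CKRZ}]\label{conj:strong}
There is a constant $C$ such that every graph $G$ of maximum degree $\Delta\ge2$ has $\chi(G)\le\max\{C\Delta/\log\Delta,\ \Delta_2(G)+3\}$.
\end{conj}

This places a transition at codegree about $\Delta/\log\Delta$. The difficulty is concentrated there: Alon observed that a sharp bound at the transition would give the asymptotic form of the conjecture by random partitioning (see~\cite[Sec.~7]{CKRZ}).

Two earlier results approach the transition from below. As the main tool for their sphere packing bound, Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} found independent sets of size $(1-o(1))|V(G)|\log\Delta/\Delta$ when $\Delta_2(G)\le2^{-7}\Delta/\log^7\Delta$. Bradshaw, Dhawan, Methuku and Wigal~\cite{BDMW} obtained (list) colorings with $(1+o(1))\Delta/\log\Delta$ colors when $\Delta_2(G)\le\Delta/\log^{32}\Delta$. Our main result lowers both exponents to $1+o(1)$.

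\begin{thm}\label{thm:main}
For every $\eps>0$ there is $C$ such that the following holds for all $\Delta\ge C$. If
\[
\Delta(G)\le\Delta\qquad\text{and}\qquad\Delta_2(G)\le\frac{\Delta}{C\log\Delta\,\log\log\Delta},
\]
then $\chi(G)\le(1+\eps)\Delta/\log\Delta$.
\end{thm}

\noindent
Cliques show that the conclusion fails at codegree $(1+2\eps)\Delta/\log\Delta$, so the hypothesis is optimal up to a factor $O(\log\log\Delta)$. The leading constant is the best known even for graphs of girth five~\cite{Kim}. Our graphs may contain cliques of order $\Delta/\log^{1+o(1)}\Delta$, so results about a fixed forbidden subgraph, such as~\cite{Joh,DTY}, do not apply. The theorem of Alon, Krivelevich and Sudakov~\cite{AKS} on sparse neighborhoods gives only $O(\Delta/\log\log\Delta)$.

From Theorem~\ref{thm:main} we deduce a bound that holds uniformly over all codegrees.

\begin{thm}\label{thm:all}
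There is a constant $C$ such that, for all $\Delta\ge2$ and $0<\zeta\le1$, every graph with $\Delta(G)\le\Delta$ and $\Delta_2(G)\le\zeta\Delta$ satisfies
\[
\chi(G)\le C\max\Big\{\frac1{\log\Delta},\ \zeta\log\frac2\zeta\Big\}\Delta .
\]
In particular, $\chi(G)=O(\max\{\Delta/\log\Delta,\ \Delta_2(G)\log\log\Delta\})$ as $\Delta\to\infty$.
\end{thm}

\noindent
The corresponding bound in~\cite{BDMW} has $\zeta^{1/32}$ in place of $\zeta\log(2/\zeta)$. For fixed $\zeta$, Theorem~\ref{thm:all} is weaker than Vu's prediction; its content is that it holds all the way down to the transition. Some loss in the second term of Conjecture~\ref{conj:strong} is unavoidable, since a short example shows that $3$ cannot be replaced by any constant (Appendix~\ref{app}). We do not know whether the factor $\log\log\Delta$ is needed, and we do not treat list coloring.

\paragraph{Outline of the paper.}
Section~\ref{sec:prelim} sets up weighted graphs and a potential function. The two central steps are the construction of the spectral correction in Section~\ref{sec:correction} and the estimate of its effect on the potential in Section~\ref{sec:drift}. Section~\ref{sec:independent} runs the nibble. Sections~\ref{sec:coloring} and~\ref{sec:adaptation} derive Theorems~\ref{thm:main} and~\ref{thm:all}, and Section~\ref{sec:conclusion} lists some open problems.

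\section{Notation and preliminaries}\label{sec:prelim}

Graphs are finite and simple, logarithms are natural, and $N[x]$ is the closed neighborhood of $x$. We use the Lov\'asz Local Lemma in the following form. If each of finitely many events has probability at most $\pi$ and is mutually independent of all but at most $d$ others, and $4\pi(d+1)\le1$, then with positive probability none occurs.

\subsection{Weights and kernels}

A \emph{weighting} is a function $p:V\to[0,\infty)$, where $V=V(G)$. Put $p(S)=\sum_{v\in S}p_v$ and $W=p(V)$. For a tuple $T$, put $p_T=\prod_{v\in T}p_v$, with multiplicity. Whenever $p$ is fixed, we ignore the vertices of weight zero.

A \emph{kernel} is a function $F:V\times V\to\mathbb R$. It acts on $L^2(p)$ by $(Ff)(x)=\sum_yF(x,y)f(y)p_y$, and products and powers of kernels refer to composition of these operators. Entrywise products and powers are written $F\circ F'$ and $F^{\circ j}$. The notation $|F|$ and the relation $\le$ are entrywise, while $\preceq$ is the positive semidefinite order. We write
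\[
\int F=\sum_{x,y}p_xp_yF(x,y).
\]
The operator, Hilbert--Schmidt and trace norms are $\|F\|$, $\|F\|_2=(\int F^{\circ2})^{1/2}$ and $\|F\|_*$. Recall that $|F|\le F'$ implies $\|F\|\le\|F'\|$, and that a symmetric $F$ has $\|F\|\le\max_x\sum_yp_y|F(x,y)|$.

Let $A(x,y)=1$ if $y\in N[x]$, and $A(x,y)=0$ otherwise. The \emph{weighted codegree} is the kernel $c=A^2$, so that $c(x,y)=p(N[x]\cap N[y])$.

\begin{lem}\label{lem:schur}
If $-X\preceq Y\preceq X$, then $-X^{\circ j}\preceq Y^{\circ j}\preceq X^{\circ j}$ for all $j\ge1$. In particular, $\int Y^{\circ j}\le\int X^{\circ j}$.
\end{lem}
\begin{proof}
Use induction, the Schur product theorem and the identity
\[
2(X\circ X'\pm Y\circ Y')=(X+Y)\circ(X'\pm Y')+(X-Y)\circ(X'\mp Y').\qedhere
\]
\end{proof}

Let $\nu$ be a probability measure on $V$, and let $H\succeq0$ have eigenvalues $\tau_k$ as an operator on $L^2(\nu)$. Put $\Theta_\nu(H)=\sum_k\min\{\tau_k,\tau_k^2\}$. The function $\min\{\tau,\tau^2\}$ is increasing and $2$-Lipschitz on $[0,\infty)$. Hence, by monotonicity of eigenvalues, if $H,H_0,H_1\succeq0$ and $H\preceq H_0+H_1$, then
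\begin{equation}\label{eq:lip}
\Theta_\nu(H)\le\Theta_\nu(H_0)+2\sum_x\nu_xH_1(x,x).
\end{equation}
A Gaussian second moment computation bounds $\Theta_\nu(H)$ in terms of the entries of $H$.

\begin{lem}\label{lem:gauss}
If $H\succeq0$ and $0<a\le1$, then $\Theta_\nu(H)\le8a^{-2}\log\sum_{x,y}\nu_x\nu_ye^{aH(x,y)}$.
\end{lem}
\begin{proof}
On the support of $\nu$, write $H(x,y)=\langle v_x,v_y\rangle$, where $\sum_x\nu_xv_x(k)^2=\tau_k$. Let $\xi$ be a standard Gaussian vector, choose $x$ independently according to $\nu$, and put $Y=\xi+\sqrt a\,v_x$. The density $f$ of $Y$ with respect to the law of $\xi$ satisfies $\E f(\xi)^2=\sum_{x,y}\nu_x\nu_ye^{aH(x,y)}$.

Let $s_k=\min\{1,a\tau_k\}/4$. By the inequalities of Jensen and Cauchy--Schwarz,
\[
\exp\Big(\tfrac12\sum_ks_k(1+a\tau_k)\Big)\le\E\exp\Big(\tfrac12\sum_ks_kY_k^2\Big)\le\big(\E f(\xi)^2\big)^{1/2}\prod_k(1-2s_k)^{-1/4}.
\]
Since $\frac12\log(1-2s)\ge-s-2s^2$ for $0\le s\le1/4$, we obtain
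\[
\log\E f(\xi)^2\ge\sum_k(a\tau_ks_k-2s_k^2)\ge\tfrac12\sum_ka\tau_ks_k\ge\tfrac18a^2\Theta_\nu(H).\qedhere
\]
\end{proof}

\subsection{The potential}

Until the end of Section~\ref{sec:independent}, fix $0<\eps<1/10$ and $s\ge1$. Fix $0<\lambda<1/10$ sufficiently small in terms of $\eps$, and let $\Delta$ be sufficiently large in terms of all three. Set
\[
L=\log\Delta,\qquad K=\lceil3L/\eps\rceil,\qquad J=20K,\qquad m=2\lceil3(s+7)\log L\rceil,\qquad b=\frac{\lambda}{4m}.
\]
Note that $m$ is even. With $e_J(z)=\sum_{i=0}^Jz^i/i!$ and $\theta\in[\eps,2]$, define the polynomial
\[
\psi(z)=\psi_\theta(z)=(z/b)^m\,e_J(\theta z).
\]
Uniformly for $0\le z\le2K$, we have
\begin{equation}\label{eq:trunc}
(1-o(1))e^z\le e_{J-1}(z)\le e_J(z)\le e^z.
\end{equation}
For $z>0$ and $z'\ge0$, we also have
\begin{equation}\label{eq:psi}
\psi'(z)\le\Big(\frac mz+2\Big)\psi(z),\qquad\psi''(z)\le\Big(\frac mz+2\Big)^2\psi(z),\qquad e_J(z+z')\le e^{z'}e_J(z).
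\end{equation}
The \emph{potential} of a weighting is $\Psi=\sum_xp_x\Psi_x$, where
\[
\Psi_x=\sum_yp_y\psi(c(x,y)).
\]
The term $y=x$ is included. We call $p$ \emph{$\theta$-good} if every $x$ of positive weight has $p_x\ge\Delta^{-2}$ and $\Psi_x\le1$. In that case $\Psi\le W$.

\begin{lem}\label{lem:good}
If $p$ is $\theta$-good, then every $x$ of positive weight satisfies the following.
\begin{enumerate}[(a)]
\item $c(x,y)\le c(x,x)\le K$ for all $y$.
\item $\sum_yp_yc(x,y)^m\le b^m$.
\item $\sum_yp_y(2+m^2/c(x,y))\psi(c(x,y))\le L^3$, where terms with $c(x,y)=0$ are omitted. In particular, $\sum_yp_y\psi'(c(x,y))\le L^3$.
\end{enumerate}
\end{lem}
\begin{proof}
The term $y=x$ gives $\psi(c(x,x))\le\Delta^2$, whereas $\psi(K)\ge e_J(\eps K)\ge\Delta^3/2$. This proves~(a), and~(b) is immediate. For~(c), note that $\psi(z)/z\le\psi(z)/b+2z/b^2$ for all $z>0$, and that $\sum_yp_yc(x,y)=\sum_{z\in N[x]}p_zc(z,z)\le K^2$.
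\end{proof}

\paragraph{Proof strategy.}
We build an independent set in many small rounds. Each vertex is picked at a rate equal to its weight, and the neighbors of picked vertices receive weight zero. The other weights increase so that each weight remains a martingale. Weighted processes of this kind go back to Kahn~\cite{Kahn} and Johansson~\cite{Joh}; see also Martinsson and Steiner~\cite{MS}.

The obstacle is that the product $p_xp_y$ grows in expectation at rate $c(x,y)$. We therefore need an exponential moment of the codegrees, which is what $\Psi$ measures. In an ordinary nibble, however, a set of weight $z$ can fluctuate with variance of order $z^2$, and this is too much for an exponential moment. The remedy is that, on picking $u$, we also slightly adjust the weights of the \emph{non-neighbors} of $u$. The adjustment cancels the large eigenvalues of $A$ and reduces the variance to $O(\lambda^2z)$. Then $\Psi$ stays small as $\theta$ decreases at about unit speed, and few vertices have to be discarded to keep the weighting good.

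\section{Spectral correction}\label{sec:correction}

In this section we construct a kernel $R$ that agrees with $A$ wherever $A=1$, is small elsewhere, and has small operator norm. Picking $u$ will multiply $p_v$ by $1-R(v,u)$.

Call a symmetric kernel $F$ \emph{$a$-dominated} if $F^2\preceq H$ for some kernel $H$ with $|H|\le a^2c$. We record three properties.
\begin{enumerate}[(D1)]
\item If $M$ is symmetric, $|M|\le A$, and $g$ is a polynomial with $|g|\le a$ on the spectrum of $M$, then $Mg(M)$ is $a$-dominated. Indeed, $(Mg(M))^2\preceq a^2M^2$ and $|M^2|\le c$.
\item If $F$ is $a$-dominated and $F'$ is $a'$-dominated, then $F\pm F'$ is $(a+a')$-dominated. Indeed, $(F\pm F')^2\preceq(a+a')(F^2/a+F'^2/a')$.
\item If $F$ is $a$-dominated and $0\preceq\rho\preceq F^2$, then $\int\rho^{\circ j}\le a^{2j}\int c^{\circ j}$ by Lemma~\ref{lem:schur}. Also $\int Q\circ\rho\le a^2\int Q\circ c$ whenever $Q\succeq0$ and $Q\ge0$.
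\end{enumerate}

\begin{lem}\label{lem:R}
For every $\theta$-good weighting there is a symmetric kernel $R=R_0+R_1$, with $R_0$ and $R_1$ symmetric, such that the following hold.
\begin{enumerate}[(a)]
\item $R(x,y)=1$ if $y\in N[x]$, and $|R(x,y)|\le2/m$ otherwise.
\item $\|R\|,\|R_0\|\le2\lambda$, and $R^2(x,x)\le9K$ for every $x$.
\item $R_0$ is $(1+2/m)$-dominated, and $A/2-R_0$ is $1$-dominated.
\item $\|R_1\|\le2^{-m}$, $\int|R_1|\le2^{-m}W$ and $\|R_1\|_2^2\le2^{-m}W$.
\item The rows $R_0(x,\cdot)$ and $R_1(x,\cdot)$ are supported on, and determined by, the weighted ball of radius $L^3/10$ about $x$.
\end{enumerate}
\end{lem}

The key point is that the part of $A$ belonging to large eigenvalues has small entries, because its entrywise powers can be compared with those of $c$. This comparison is in the spirit of the spectral positivity arguments of Kelley and Meka~\cite{KM} and Kelley, Lovett and Meka~\cite{KLM}.

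\begin{proof}
Let $n=\lceil K^2/\lambda^2\rceil$ and $f(z)=(1-z^2/K^2)^n$. For $|z|\le K$ we have
\begin{equation}\label{eq:filter}
0\le f(z)\le1,\qquad|zf(z)|\le\lambda,\qquad|z-zf(z)|\le|z|\min\{1,nz^2/K^2\}\le2z^2/\lambda.
\end{equation}
Starting with $M_0=A$, define for $0\le i<m$
\[
B_i=M_i-M_if(M_i),\qquad D_i=B_i\circ\one_{\{|B_i|>1/m\}},\qquad M_{i+1}=m\,A\circ(B_i-D_i).
\]
Each $M_i$ is symmetric with $|M_i|\le A$, so $\|M_i\|\le K$ by Lemma~\ref{lem:good}(a). Writing $1-A$ for the entrywise complement of $A$, put
\[
R=A-(1-A)\circ\sum_{i<m}m^{-i}(B_i-D_i).
\]
Then~(a) holds. Since $(1-A)\circ(B_i-D_i)=B_i-D_i-M_{i+1}/m$, we have $R=R_0+R_1$ with
\[
R_0=\sum_{i<m}m^{-i}M_if(M_i)+m^{-m}M_m,\qquad R_1=\sum_{i<m}m^{-i}D_i.
\]
Part~(c) follows from (D1) and (D2). For its second half, note that $A/2-Af(A)$ is $\frac12$-dominated. Part~(e) holds because the construction applies a polynomial of degree $2n+1$ in each of $m$ steps, and $mn=o(L^3)$.

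For~(d), observe that~\eqref{eq:filter} gives $\pm mB_i\preceq(2m/\lambda)M_i^2$. By Lemma~\ref{lem:schur},
\[
\pm(mB_i)^{\circ m}\preceq(2m/\lambda)^m(M_i^2)^{\circ m}.
\]
The right side is a nonnegative kernel. As $|M_i^2|\le c$, Lemma~\ref{lem:good}(b) bounds its weighted row sums by $(2mb/\lambda)^m=2^{-m}$. Hence $\|(mB_i)^{\circ m}\|\le2^{-m}$ and $\int(mB_i)^{\circ m}\le2^{-m}W$. Both $m|D_i|$ and $m^2D_i^{\circ2}$ are entrywise at most $(mB_i)^{\circ m}$, so~(d) follows by summing over $i$.

Finally, $\|R_0\|\le\lambda/(1-1/m)+m^{-m}K$ by~\eqref{eq:filter}, which with~(d) gives the norm bounds in~(b). Moreover, $B_i^2(x,x)\le M_i^2(x,x)\le K$ and $|R|\le A+\sum_im^{-i}|B_i|$. So every row of $R$ has $L^2(p)$-norm at most $3\sqrt K$.
\end{proof}

\section{The drift of the potential}\label{sec:drift}

Fix a $\theta$-good weighting $p$ and the kernel $R$ from Lemma~\ref{lem:R}. Only vertices of
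\[
U=\Big\{u:\sum_zp_z|R_1(z,u)|\le1\Big\}
\]
will be picked. By Lemma~\ref{lem:R}(d), $p(V\setminus U)\le2^{-m}W$. For a tuple $T$, define
\begin{equation}\label{eq:gamma}
\gamma_T=\sum_{u\in U}p_u\Big(\prod_{v\in T}(1-R(v,u))-1+\sum_{v\in T}R(v,u)\Big).
\end{equation}
This will be the rate at which $p_T$ grows in expectation. The potential is a polynomial $\Psi=\sum_Ta_Tp_T$ in the weights, with $a_T\ge0$. We define its \emph{drift} to be $\cL\Psi=\sum_Ta_Tp_T\gamma_T$. Put
\[
\Phi=\sum_{x,y}p_xp_y\,c(x,y)\,\psi(c(x,y)).
\]
This section is devoted to the following estimate.

\begin{lem}\label{lem:drift}
$\cL\Psi\le(1+\eps/2)\Phi+(m/10)\Psi+2^{-m/2}L^5W$.
\end{lem}

For $x,y\in V$ and $u\in U$, we abbreviate
\[
S=S_{xy}=N[x]\cap N[y],\qquad c=p(S),\qquad r=R(x,u),\qquad r'=R(y,u),\qquad h=(R\one_S)(u).
\]
By Lemma~\ref{lem:R}(a), $-2c/m\le h\le c$. Expanding the definition gives
\[
\cL\Psi=\sum_{x,y}\sum_{u\in U}p_xp_yp_u\Big((1-r)(1-r')\psi(c-h)-\psi(c)+(r+r')\psi(c)+h\psi'(c)\Big).
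\]
The expression in brackets is the sum of the four terms
\begin{align*}
t_1&=rr'\psi(c),&t_2&=(1-r)(1-r')\big(\psi(c-h)-\psi(c)+h\psi'(c)\big),\\
t_3&=(r+r')h\psi'(c),&t_4&=-rr'h\psi'(c).
\end{align*}
Let $\Sigma_i$ be the contribution of $t_i$ to $\cL\Psi$, and put $\delta=2^{-m/2}L^4W$. We will prove that
\begin{equation}\label{eq:four}
\Sigma_1\le(1+o(1))\Phi+\delta,\qquad\Sigma_i\le O(\lambda\eps^{-2})(\Phi+m\Psi)+\delta\quad(i=2,3,4).
\end{equation}
The constants implied by $O(\cdot)$ in this section are absolute, so Lemma~\ref{lem:drift} follows from the choice of $\lambda$.

We write $\rho=R\one_UR$, where $\one_U$ acts by multiplication. Thus $\rho(x,y)=\sum_{u\in U}p_urr'$ and $0\preceq\rho\preceq R^2$.

\subsection{Growth of pairs}

Let $Q(x,y)=\psi(c(x,y))$. Then $Q\ge0$, and $Q\succeq0$ by the Schur product theorem. Also $\|Q\|\le1$, because its weighted row sums are the $\Psi_x$. Since $\rho\preceq(1+1/m)R_0^2+(1+m)R_1^2$, property (D3) and Lemma~\ref{lem:R} give
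\[
\Sigma_1=\int Q\circ\rho\le(1+1/m)(1+2/m)^2\Phi+(1+m)\|R_1\|_2^2\le(1+o(1))\Phi+\delta.
\]

\subsection{Fluctuation of codegrees}

Let $h_-=\max\{-h,0\}\le2c/m$. Taylor's theorem and~\eqref{eq:psi} give, for $c>0$,
\begin{equation}\label{eq:t2}
t_2\le h^2\psi''(c+h_-)=O(1)\,h^2\Big(1+\frac{m^2}{c^2}\Big)e^{\theta h_-}\psi(c).
\end{equation}
If $c=0$, then $t_2=0$.

\emph{Terms with $h\ge-2$.} Here $e^{\theta h_-}=O(1)$. We use two bounds on $\sum_up_uh^2=\|R\one_S\|^2$. The first is $\|R\one_S\|^2\le4\lambda^2p(S)$, from Lemma~\ref{lem:R}(b). For the second, the inequality $z\le2b+2b(z/2b)^m$ and Lemma~\ref{lem:good}(b) give
\[
\sum_{z,z'\in S}p_zp_{z'}c(z,z')\le2b\,p(S)^2+2^{-m}p(S).
\]
Hence $\|R\one_S\|^2=O(b\,p(S)^2+2^{-m}p(S))$ by Lemma~\ref{lem:R}(c) and~(d). Apply the first bound to the summand $1$ in~\eqref{eq:t2}, and the second to the summand $m^2/c^2$. By Lemma~\ref{lem:good}(c), these terms contribute
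\[
O\big(\lambda^2\Phi+m^2b\Psi+2^{-m}L^3W\big)\le O(\lambda)(\Phi+m\Psi)+\delta/2.
\]

\emph{Terms with $h<-2$.} Here $c>m$. Put $F=A/2-R_0$ and $w=(F\one_S)(u)$. Since $A\ge0$ and $u\in U$, we have $-h\le w+1$. Thus $w>1$, and~\eqref{eq:t2} gives
\[
t_2=O\big(w^m\cosh(\theta w)\,\psi(c)\big).
\]
The function $w^m\cosh(\theta w)$ is a power series with nonnegative coefficients and only even powers. For even $j\ge2$, write $w^j=\langle\one_S^{\otimes j},F(u,\cdot)^{\otimes j}\rangle$ in $L^2(p)^{\otimes j}$. Summing over all $x,y,u$, the Cauchy--Schwarz inequality gives
\[
\sum_{x,y,u}p_xp_yp_u\psi(c)w^j\le\Big\|\sum_{x,y}p_xp_y\psi(c)\one_{S_{xy}}^{\otimes j}\Big\|\cdot\Big\|\sum_up_uF(u,\cdot)^{\otimes j}\Big\|\le\int c^{\circ j}.
\]
Indeed, $p(S_{xy}\cap S_{x'y'})\le c(x,x')$, so the square of the first norm is at most
\[
\sum_{x,x'}p_xp_{x'}\Psi_x\Psi_{x'}c(x,x')^j\le\int c^{\circ j}.
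\]
The square of the second is $\int(F^2)^{\circ j}\le\int c^{\circ j}$, by (D3) and Lemma~\ref{lem:R}(c). Summing over $j$ and using~\eqref{eq:trunc}, the terms with $h<-2$ contribute
\[
O\Big(\sum_{x,y}p_xp_yc^m\cosh(\theta c)\Big)=O(b^m\Psi)\le\delta/2.
\]
This proves~\eqref{eq:four} for $\Sigma_2$.

\subsection{The linear cross term}

Define $\phi(x,z)=\sum_yp_y\psi'(c(x,y))A(x,z)A(y,z)$. By symmetry in $x$ and $y$, we have $\Sigma_3=2\int\phi\circ\rho$. Lemma~\ref{lem:good} and~\eqref{eq:psi} give
\[
0\le\phi\le L^3A,\qquad\|\phi\|_2\le L^3\sqrt{KW},\qquad\int\phi=\sum_{x,y}p_xp_yc\,\psi'(c)\le m\Psi+2\Phi.
\]
Let $\rho_0=R_0\one_UR_0$. Then $\|\rho-\rho_0\|_2\le(\|R\|+\|R_0\|)\|R_1\|_2\le2^{-m/2}\sqrt W$. By (D3) and Lemma~\ref{lem:good}(b), $\int\rho_0^{\circ m}\le(2b)^mW$. Since $z\le\lambda+\lambda(z/\lambda)^m$ for all real $z$,
\[
\Sigma_3\le2\lambda\int\phi+2L^3(2b/\lambda)^mW+2\cdot2^{-m/2}L^3\sqrt K\,W\le O(\lambda)(\Phi+m\Psi)+\delta.
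\]

\subsection{The cubic term}

To bound $\Sigma_4$ we must exploit cancellation in $R$. We do so by writing the kernel with entries $\psi'(c(x,y))$ as a mixture of product measures, and treating each of these separately. For a probability measure $\nu$ on the support of $p$, define
\[
\tau(\nu)=-\sum_{x,y}\nu_x\nu_y\sum_{u\in U}p_u\,rr'h,\qquad\mathcal M(\nu)=\sum_{x,y}\nu_x\nu_ye^{\theta c(x,y)/2}.
\]

\begin{lem}\label{lem:cubic}
$\tau(\nu)\le2^{10}\lambda\eps^{-2}\log\mathcal M(\nu)+8\lambda\sum_x\nu_xR_1^2(x,x)$.
\end{lem}
\begin{proof}
Let $X,Y:L^2(p)\to L^2(\nu)$ be the operators with kernels $A$ and $R$. The operator $Z=X^*Y$ has kernel $Z(z,u)=\sum_x\nu_xA(x,z)R(x,u)$. Expanding $h$, we find
\[
\tau(\nu)=-\sum_z\sum_{u\in U}p_zp_uR(z,u)Z(z,u)^2.
\]
The operator $H=XX^*+YY^*$ on $L^2(\nu)$ has kernel $c+R^2$. Let $\tau_k$ be its eigenvalues, and let $P$ be the spectral projection for the eigenvalues exceeding $1$. Split $Z$ into $Z_1=X^*PY$ and $Z_2=X^*(1-P)Y$. Then
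\[
\|Z_1\|_*\le\|PX\|_2\|PY\|_2\le\frac12\sum_{\tau_k>1}\tau_k,\qquad
\|Z_2\|_2^2\le\tr\big((1-P)H^2\big)=\sum_{\tau_k\le1}\tau_k^2.
\]
The second bound holds because the compressions of $XX^*$ and $YY^*$ by $1-P$ both lie between $0$ and $(1-P)H$.

Now $Z^{\circ2}=Z_1\circ(Z_1+2Z_2)+Z_2^{\circ2}$, and
\[
(Z_1+2Z_2)(z,u)=\langle A(\cdot,z),(2-P)R(\cdot,u)\rangle_{L^2(\nu)}.
\]
These two vectors have norms at most $1$ and $2$. Entrywise multiplication by such a kernel increases the trace norm by a factor of at most $2$; it suffices to check this on kernels of rank one, where it is the Cauchy--Schwarz inequality. Using $\|R\one_U\|\le2\lambda$ for the first part of $Z^{\circ2}$ and $R\ge-2/m$ for the second, we get
\[
\tau(\nu)\le2\lambda\cdot2\|Z_1\|_*+\frac2m\|Z_2\|_2^2\le2\lambda\,\Theta_\nu(c+R^2).
\]

Finally, $R^2\preceq2R_0^2+2R_1^2$. By Lemma~\ref{lem:R}(c), we therefore have $c+R^2\preceq H_0+2R_1^2$ for some $H_0\succeq0$ with $|H_0|\le4c$. Apply~\eqref{eq:lip}, and then Lemma~\ref{lem:gauss} to $H_0$ with $a=\theta/8$.
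\end{proof}

For a tuple $T\in V^j$, let $V_T=\bigcap_{z\in T}N[z]$ and $w_T=p_T\,p(V_T)^2$. When $w_T>0$, let $\nu_T$ be the normalized restriction of $p$ to $V_T$. For every kernel $F$,
\begin{equation}\label{eq:mix}
\int c^{\circ j}\circ F=\sum_{T\in V^j}w_T\sum_{x,y}\nu_T(x)\nu_T(y)F(x,y).
\end{equation}
Write $\psi'(z)=\sum_{i=0}^J\kappa_iz^{m+i-1}$, where $\kappa_i=(m+i)\theta^i/(i!\,b^m)$. By~\eqref{eq:mix},
\[
\Sigma_4=\sum_{i=0}^J\kappa_i\sum_{T\in V^{m+i-1}}w_T\,\tau(\nu_T).
\]
Apply Lemma~\ref{lem:cubic} to each term. By~\eqref{eq:mix} and Lemma~\ref{lem:good}(c), the terms involving $R_1$ total at most $8\lambda L^3\|R_1\|_2^2\le\delta$. For the others, we use $\log\mathcal M\le i+e^{-i}\mathcal M-1$ and apply~\eqref{eq:mix} again. This gives
\[
\Sigma_4\le\delta+2^{10}\lambda\eps^{-2}\sum_{x,y}p_xp_y\,g(c),\qquad\text{where}\quad g(z)=\sum_{i=0}^J\kappa_iz^{m+i-1}\big(i+e^{\theta z/2-i}-1\big).
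\]

We claim that $g(z)\le6(m+2z)\psi(z)$ for $0\le z\le K$. Since $i\kappa_i\le2\theta\kappa_{i-1}$ for $i\ge1$, the summands $i$ contribute at most $4z\psi'(z)\le4(m+2z)\psi(z)$. If $z\le1$, the rest is at most $(e^z-1)\psi'(z)\le2z\psi'(z)\le2(m+2z)\psi(z)$. If $1<z\le K$, then by~\eqref{eq:trunc} the rest is at most
\[
b^{-m}z^{m-1}(m+2z)\,e^{\theta z(1/2+1/e)}\le2(m+2z)\psi(z).
\]
The claim follows. This proves~\eqref{eq:four} for $\Sigma_4$ and completes the proof of Lemma~\ref{lem:drift}.

\section{Independent sets}\label{sec:independent}

We now run the nibble. Besides the size of the resulting set, we record two further properties that are needed for coloring.

\begin{thm}\label{thm:independent}
For $0<\eps<1/10$ and $s\ge1$ there is $C$ such that the following holds for all $\Delta\ge C$, with $L=\log\Delta$ and $\mu=(1-4\eps)L/\Delta$. There is a rule which, given a graph $G$ with $\Delta(G)\le\Delta$ and $\Delta_2(G)\le\Delta/(CL\log L)$ and independent random labels on its vertices, outputs an independent set $I$ such that:
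\begin{enumerate}[(a)]
\item $\Prob(v\in I)\le\mu$ for every $v$, and $\E|I|\ge(1-L^{-s})\mu|V|$;
\item $\E|I\cap S|^2\le6(\mu|S|+\mu^2|S|^2)$ for every $S\subseteq V$;
\item whether $v\in I$ is determined by the labeled ball of radius $\Delta^{1/9}$ about $v$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\eta=1/\lceil\Delta^{1/10}\rceil$, and let $\theta_t=\eps+(1+\eps)(1-t\eta)$ for $0\le t\le1/\eta$. We construct $\theta_t$-good weightings $p^t$. Write $W^t$ for the total weight of $p^t$, and $\Psi^t$ for its potential with parameter $\theta_t$.

\emph{The initial weighting.} Set $p^0_v=\mu$ for all $v$. If $C$ is large enough, then $c(x,y)\le\mu(\Delta_2(G)+2)\le b/2$ for $x\ne y$. Hence $\psi(c(x,y))\le4\cdot2^{-m}c(x,y)/b$ for $x\ne y$, while $\sum_yp_yc(x,y)\le L^2$. Also $\theta_0c(x,x)\le(1-2\eps)L$, so $\mu\psi(c(x,x))\le\Delta^{-2\eps+o(1)}$. Altogether $\Psi_x\le2^{-m}L^3$ for each $x$. Thus $p^0$ is $\theta_0$-good and $\Psi^0\le2^{-m}L^3W^0$.

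\emph{One round.} Let $0\le t<1/\eta$. The weighting $p=p^t$ is $\theta_t$-good, and hence $\theta_{t+1}$-good. Form $R$ and $U$ as above. Using the labels, draw independent Poisson variables $X_u$ of mean $\eta p_u$ for $u\in U$, and set $X_u=0$ for other vertices. Add $u$ to $I$ if $X_u=1$ and $X_w=0$ for all $w\in N(u)$. Put
\[
\tilde p_v=p_v\prod_{u\in U}(1-R(v,u))^{X_u}\,e^{\eta p_uR(v,u)}.
\]
To obtain $p^{t+1}$, set to zero the weight of every $x$ with $\tilde p_x<\Delta^{-2}$ or $\tilde\Psi_x>1$. Here $\tilde\Psi_x$ is computed from $\tilde p$ with parameter $\theta_{t+1}$. Each $\Psi_x$ is increasing in the weights, so $p^{t+1}$ is $\theta_{t+1}$-good.

If $X_u\ge1$, then $\tilde p$ vanishes on $N[u]$. So $I$ is independent, and no vertex is added twice. By Lemma~\ref{lem:R}(e), each round looks a distance at most $L^3$, which gives~(c).

\emph{The potential.} Condition on the past. The Poisson generating function gives
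\begin{equation}\label{eq:moment}
\E\,\tilde p_T=p_Te^{\eta\gamma_T}
\end{equation}
for every tuple $T$, with $\gamma_T$ as in~\eqref{eq:gamma}. In particular, $\E\tilde p_v=p_v$. If $-2/m\le r_i\le1$ for $1\le i\le k$, then telescoping shows that
\[
\Big|\prod_i(1-r_i)-1+\sum_ir_i\Big|\le(1+2/m)^k\sum_{i<j}|r_ir_j|.
\]
By Lemma~\ref{lem:R}(b), every tuple of length $k\le m+J+2$ therefore has
\[
|\gamma_T|\le9Kk^2(1+2/m)^k=\Delta^{o(1)}.
\]
So $e^{\eta\gamma_T}\le1+\eta\gamma_T+\eta^2\Delta^{o(1)}$ for all tuples occurring in the potential.

By convexity of $e_J$ and~\eqref{eq:trunc}, for $0\le z\le K$ we have
\[
\big(1+(1+\eps/2)\eta z\big)\psi_{\theta_{t+1}}(z)\le\psi_{\theta_t}(z).
\]
Thus the decrease of $\theta$ absorbs the term $\Phi$ in Lemma~\ref{lem:drift}. Applying that lemma with $\theta=\theta_{t+1}$, we obtain
\[
\E\tilde\Psi\le(1+\eta m/9)\Psi^t+\eta\,2^{-m/2}L^5W^t.
\]

We now remove the conditioning. Let $Y^t$ be the total weight discarded in the first $t$ rounds at vertices with $\tilde\Psi_x>1$. Discarding such vertices lowers the potential by at least their total weight. Also $\E W^t\le W^0$. Hence
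\[
\E(\Psi^{t+1}+Y^{t+1})\le(1+\eta m/9)\,\E(\Psi^t+Y^t)+\eta\,2^{-m/2}L^5W^0.
\]
It follows that, for every $t$,
\[
\E Y^t\le e^{m/9}\big(2^{-m}L^3+2^{-m/2}L^5\big)W^0\le e^{-m/5}L^6W^0\le L^{-s-1}W^0.
\]
The weight discarded for being below $\Delta^{-2}$ totals at most $|V|\Delta^{-2}\le W^0/\Delta$. Therefore $\E W^t\ge(1-2L^{-s-1})W^0$ for all $t$.

\emph{Proof of (a).} Given the past, a vertex $u$ joins $I$ in round $t$ with probability at most $\eta p^t_u$. If $u\in U$, this probability is at least $\eta p^t_ue^{-\eta K}$. As $\E p^t_u\le\mu$, we get $\Prob(u\in I)\le\mu$. As $p^t(U)\ge(1-2^{-m})W^t$, we get
\[
\E|I|\ge e^{-\eta K}(1-2^{-m})\sum_{t<1/\eta}\eta\,\E W^t\ge(1-L^{-s})\mu|V|.
\]

\emph{Proof of (b).} Put $\sigma=\mu|S|$. We have $\gamma_{(v,w)}=\rho(v,w)$ and $\|\rho\|\le1$. Given the past,~\eqref{eq:moment} thus yields
\[
\E\,\tilde p(S)^2\le(1+\eta^2\Delta^{o(1)})p(S)^2+\eta\,p(S).
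\]
By iteration, $\E\,p^t(S)^2\le2(\sigma^2+\sigma)$ for all $t$. Now $|I\cap S|$ is at most the sum of $X_u$ over all $u\in S$ and all rounds. This sum is a martingale of variance at most $\sigma$, plus a nonnegative compensator that is at most $\eta\sum_{t<1/\eta}p^t(S)$. Hence $\E|I\cap S|^2\le2\sigma+4(\sigma^2+\sigma)$.
\end{proof}

\section{Colorings}\label{sec:coloring}

Theorem~\ref{thm:independent} only says that most vertices are likely enough to be chosen. A fixed point argument upgrades this to all vertices, after which we color in batches. Both steps follow the scheme of Deng, Tang and Yang~\cite[Sec.~3]{DTY}, who credit the second to Bowen, M\'ath\'e and Pikhurko. We give the details because we must also keep track of codegrees.

Fix $0<\eps<1/10$, put $k=\lceil1/\eps\rceil$, and take $C$ from Theorem~\ref{thm:independent} with $s=2k$. As before, $\Delta$ is sufficiently large, $L=\log\Delta$ and $\mu=(1-4\eps)L/\Delta$.

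\begin{lem}\label{lem:uniform}
If $\Delta(G)\le\Delta$ and $\Delta_2(G)\le\Delta/(CL\log L)$, then $G$ has random independent sets $I_1,\dots,I_k$ such that:
\begin{enumerate}[(a)]
\item $\frac1k\sum_a\Prob(v\in I_a)\ge(1-8\eps)L/\Delta$ for every vertex $v$;
\item $\E|I_a\cap S|^2\le13L^2$ whenever $|S|\le\Delta$;
\item each $I_a$ is a function of independent vertex labels, and whether $v\in I_a$ depends only on the labels within distance $\Delta^{1/8}$ of $v$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\omega:V\to(0,\infty)$. Give each vertex $v$ the random \emph{level} $\lfloor\log_{L^2}\omega_v+\xi_v\rfloor$, where the $\xi_v$ are independent and uniform in $[0,1]$. For $a\in\{1,\dots,k\}$, discard the vertices whose level is congruent to $a$ or $a+1$ modulo $k$. The remaining levels form intervals of $k-2$ integers, and the vertices of each interval form a \emph{class}. Two values of $\omega$ differ by a factor of less than $L^{2k-2}$ within a class, and of more than $L^2$ between classes.

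Apply Theorem~\ref{thm:independent} independently to the graph induced by each class. Then delete every chosen vertex that has a chosen neighbor in a higher class, and call the result $I_a$. Property~(c) is clear. Property~(b) follows from Theorem~\ref{thm:independent}(a) and~(b), since the classes are treated independently once the levels are given.

Condition on the levels. By Theorem~\ref{thm:independent}(a), the set chosen in a class $V'$ has expected $\omega$-weight at least
\[
\mu\,\omega(V')-L^{-2k}\mu|V'|\max_{V'}\omega\ge(1-1/L)\mu\,\omega(V').
\]
The deletions cost at most $\sum_u\Delta\mu^2\omega_u/L^2\le\mu\,\omega(V)/L$ in expectation. Each vertex is discarded for exactly two values of $a$. Hence $F_v(\omega)=\frac1k\sum_a\Prob(v\in I_a)$ satisfies
\[
\sum_v\omega_vF_v(\omega)\ge(1-3\eps)\mu\,\omega(V).
\]

The distribution of the levels depends continuously on $\omega$, so $F$ is continuous. Let $\Omega$ be the simplex of those $\omega$ with $\omega(V)=1$ and $\omega_v\ge\eps\mu/|V|$ for all $v$. By Brouwer's theorem, the map sending $\omega$ to the point of $\Omega$ nearest to $\omega-F(\omega)$ has a fixed point $\omega$. At this point, $\sum_v(\omega'_v-\omega_v)F_v(\omega)\ge0$ for all $\omega'\in\Omega$. Taking $\omega'$ to be the corner of $\Omega$ corresponding to $v$ gives $F_v(\omega)+\eps\mu\ge(1-3\eps)\mu$. This $\omega$ therefore satisfies~(a).
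\end{proof}

\begin{lem}\label{lem:batch}
Suppose that $\Delta(G)\le\Delta$ and $\Delta_2(G)\le\zeta\Delta$, where $L^{-3}\le\zeta\le1/(CL\log L)$. Then one can remove at most
\[
\frac{\eps(1+\eps)}{1-8\eps}\cdot\frac\Delta L+k
\]
independent sets so that the remaining graph has maximum degree at most $\Delta/(1+\eps)$ and maximum codegree at most $\zeta\Delta/(1+\eps)$.
\end{lem}
\begin{proof}
Let $q$ be the least multiple of $k$ with $q(1-8\eps)L/\Delta\ge\eps(1+\eps)$. Remove $q$ independent samples, $q/k$ of each $I_a$.

Consider a set $S$ with $|S|\le\sigma$, where $\sigma\in\{\Delta,\zeta\Delta\}$, and let $S'$ be its remaining part. Let $Y_j$ count the vertices of $S$ first covered by the $j$th sample, and let $\bar Y_j$ be the expectation of $Y_j$ given the earlier samples. The vertices of $S'$ are uncovered throughout, so Lemma~\ref{lem:uniform}(a) gives $\sum_j\bar Y_j\ge\eps(1+\eps)|S'|$.

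We have $e^{-y}\le1-y+y^2/2$ for $y\ge0$. With Lemma~\ref{lem:uniform}(b), this gives $\E\exp(z\sum_j(\bar Y_j-Y_j))\le\exp(13qL^2z^2/2)$ for $z>0$. Optimizing over $z$,
\[
\Prob\Big(\sum_j(\bar Y_j-Y_j)\ge\frac{\eps^2\sigma}2\Big)\le\exp\Big(-\frac{\eps^4\sigma^2}{104\,qL^2}\Big)\le e^{-\sqrt\Delta}.
\]
Outside this event, $|S|-|S'|\ge\eps(1+\eps)|S'|-\eps^2\sigma/2$, which implies $|S'|\le\sigma/(1+\eps)$.

Apply this to all neighborhoods, with $\sigma=\Delta$, and to all nonempty common neighborhoods of two vertices, with $\sigma=\zeta\Delta$. By Lemma~\ref{lem:uniform}(c), each bad event is mutually independent of all but $\Delta^{O(\Delta^{1/8})}$ others. The Local Lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\zeta=1/(CL\log L)$ and $\Delta_{(i)}=(1+\eps)^{-i}\Delta$. Apply Lemma~\ref{lem:batch} with $\Delta_{(0)},\Delta_{(1)},\dots$ and the same $\zeta$, until $\Delta_{(i)}\le\Delta/L^2$. Then color the rest greedily. There are $O(\eps^{-1}\log L)$ steps, and $\log\Delta_{(i)}=(1-o(1))L$ throughout. As $\sum_i\Delta_{(i)}\le(1+\eps)\Delta/\eps$, the number of colors is at most
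\[
\Big(\frac{(1+\eps)^2}{1-8\eps}+o(1)\Big)\frac{\Delta}{\log\Delta}.
\]
Since $\eps$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\section{Adaptation to larger codegree}\label{sec:adaptation}

Random partitioning lowers $\Delta$ while preserving the ratio between codegree and degree. It was used in this way in~\cite{BDMW}. We use repeated halving, as in~\cite{AKS}.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $C_0$ be the constant of Theorem~\ref{thm:main} for $\eps=1$. Since $\chi(G)\le\Delta+1$, we may assume that $\zeta$ is small and $\Delta$ is large. Define $d$ by
\[
\log d=\frac1{2C_0\,\zeta\log(1/\zeta)}.
\]
Then $d$ is large, $\zeta\ge1/\log^2d$, and $\zeta\le1/(C_0\log D\log\log D)$ whenever $C_0\le D\le3d$. If $\Delta\le3d$, then Theorem~\ref{thm:main} applies directly.

Otherwise, consider a graph with degrees at most $D$ and codegrees at most $\zeta D$, where $D>3d$. Put $D'=D/2+D^{2/3}$, and split the vertices at random into two parts. By Hoeffding's inequality, a given neighborhood has more than $D'$ vertices in some part with probability at most $2\exp(-2\zeta D^{1/3})$. The same bound applies to a common neighborhood having more than $\zeta D'$ vertices in some part. Each of these events is mutually independent of all but $O(D^4)$ others. So the Local Lemma gives a split in which both parts have degrees at most $D'$ and codegrees at most $\zeta D'$.

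Iterate from $D_0=\Delta$, with $D_{i+1}=D_i'$, until $D_t\le3d$. Then $D_t\ge d$ and
\[
2^tD_t=\Delta\prod_{i<t}(1+2D_i^{-1/3})\le2\Delta.
\]
Coloring the $2^t$ parts separately by Theorem~\ref{thm:main} gives
\[
\chi(G)\le2^t\cdot\frac{2D_t}{\log d}\le8C_0\,\zeta\log(1/\zeta)\,\Delta.
\]
For the last assertion of the theorem, take $\zeta=\max\{\Delta_2(G)/\Delta,\ 1/\log^2\Delta\}$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

In view of Theorem~\ref{thm:all} and Appendix~\ref{app}, we suggest the following as the surviving form of Conjecture~\ref{conj:strong}.

\begin{conj}
As $\Delta=\Delta(G)\to\infty$, we have $\chi(G)\le(1+o(1))\Delta_2(G)+O(\Delta/\log\Delta)$.
\end{conj}

A first step would be to remove the factor $\log\log\Delta$ from Theorem~\ref{thm:main}. Heuristically, a vertex may lie in about $\log\Delta$ unrelated dense spots, and we discard it as soon as one of them acquires a large weighted codegree. This is why we take $m$ of order $\log\log\Delta$ and $b$ of order $1/m$. To do better, one would need to repair such spots or compensate for the discarded weight.

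Second, does Theorem~\ref{thm:main} hold for list coloring, as the result of~\cite{BDMW} does? Section~\ref{sec:coloring} uses fresh colors in each batch, which arbitrary lists do not allow. One would presumably have to run the process for all colors at once.

Third, $\chi-\Delta_2$ is bounded above on claw-free graphs~\cite{CKRZ}, but not on graphs without an induced $K_{1,5}$ (Proposition~\ref{prop:example}). Is it bounded above on graphs without an induced $K_{1,4}$?

\appendix

\section{The additive constant}\label{app}

The following example is not used in the proofs above. It shows that Conjecture~\ref{conj:strong} cannot hold exactly as stated. It is a quadratic version of the zero-sum obstructions used to build Steiner triple systems of high chromatic index~\cite{BCHW}.

\begin{prop}\label{prop:example}
For every large $r$ there is a graph $G$ with no induced $K_{1,5}$ such that $\chi(G)\ge\Delta(G)/5$ and $\chi(G)\ge\Delta_2(G)+r/3-9$.
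\end{prop}
\begin{proof}
Let $B$ be the standard basis of $\mathbb F_4^r$, and put $n=4^r$ and $D=(n-1)/3$. Every point lies on $D$ affine lines. Let $G$ be the intersection graph of the lines that avoid $B$. It has at least $D(n-4r)/4$ vertices, no induced $K_{1,5}$, and maximum degree at most $4D$.

A point outside $B$ lies on at most one line through two points of $B$, and no line contains three points of $B$. So such a point lies on at most $D-r+1$ lines of $G$. Two intersecting lines therefore have at most $(D-r-1)+9$ common neighbors, and two disjoint lines have at most $16$. Hence $\Delta_2(G)\le D-r+8$.

Since $\sum_{t\in\mathbb F_4}t^i=0$ for $i=0,1,2$, the matrices $xx^{\mathsf T}$ sum to zero over every line, and thus over the whole space. Their sum over $B$ is the identity matrix, which has rank $r$. So any family of disjoint lines avoiding $B$ leaves at least $r$ points outside $B$ uncovered. Independent sets of $G$ thus have size at most $(n-2r)/4$, and for large $r$ we obtain
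\[
\chi(G)\ge D\,\frac{n-4r}{n-2r}\ge D-\frac{2r}3-1.\qedhere
\]
\end{proof}

\end{document}
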